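\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\New}{\mathcal{N}}
\newcommand{\Kl}{\mathcal{K}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Wd}{\mathcal{D}}
\newcommand{\lc}{\preccurlyeq}

\begin{document}

\title[The Weyl bound for growing level]{The Weyl bound for modular form $L$-functions of growing level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic or Maass newform on $\Gamma_0(q)$, and let $T$ measure the size of $|t|$ and of the weight or spectral parameter of $f$. We prove the Weyl bound $L_f(1/2+it)\ll(qT^2)^{1/6+\epsilon}$ for all levels $q\le T^{50/71}$. This extends the theorem of Jutila and Motohashi for $q=1$. The proof transforms a short fourth moment of level $q$ into a moment of level one weighted by the $q$-th Hecke eigenvalue, and estimates the latter without assuming the Ramanujan conjecture.
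\end{abstract}

\maketitle

\section{Introduction}

Let $\New(q)$ be the set of holomorphic and Maass newforms of level $q$ and trivial nebentypus, and consider the $L$-functions
\[
L_f(s)=\sum_{n=1}^{\infty}\frac{\lambda_f(n)}{n^s},\qquad f\in\New(q).
\]
Put $\nu_f=k-1$ if $f$ is holomorphic of weight $k$, and $\nu_f=2it_f$ if $f$ is a Maass form with eigenvalue $1/4+t_f^2$. In both cases $\nu_f^2$ is real. For real $t$ let
\begin{equation}\label{T def}
T=2+|t|+|\nu_f|.
\end{equation}
The analytic conductor of $L_f(1/2+it)$ is $O(qT^2)$. It has exactly this order unless $f$ is a Maass form and $|t|$ is close to $|t_f|$. The hybrid Weyl bound is the estimate
\begin{equation}\label{Weyl}
L_f(1/2+it)\ll_{\epsilon}(qT^2)^{1/6+\epsilon}.
\end{equation}
Jutila and Motohashi \cite{JM} proved it for $q=1$. We establish it for all levels up to a fixed power of $T$.

Let $0\le\theta<1/2$ be such that $|\Im t_f|\le\theta$ and $|\lambda_f(n)|\le d(n)n^{\theta}$ for all Maass newforms. By the work of Kim and Sarnak \cite{KS} one may take $\theta=7/64$.

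\begin{thm}\label{thm:main}
The estimate \eqref{Weyl} holds for all $f\in\New(q)$ and all real $t$ such that $q\le T^{(1-2\theta)/(1+\theta)}$. In particular, it holds unconditionally for
\[
q\le T^{50/71}.
\]
For $t=0$ it also holds for every $q\le T$ with no prime factor greater than $T^{50/71}$.
\end{thm}

Without any restriction on the level we obtain the following.

\begin{thm}\label{thm:all levels}
For all $q$, all $f\in\New(q)$ and all real $t$ one has
\[
L_f(1/2+it)\ll_{\epsilon}(qT)^{\epsilon}\left(q^{(1+\theta)/6}T^{1/3}+(qT)^{1/4}\right).
\]
\end{thm}

\begin{rem}
The limit of our method for \eqref{Weyl} is $q\le T$. It is reached if either Selberg's eigenvalue conjecture or the Ramanujan conjecture for level one is true. We do not reach it unconditionally for prime $q$.
\end{rem}

For level one, the Weyl exponent is due to Good \cite{Good} in the $t$-aspect, to Ivi\'c \cite{Iv} and Jutila \cite{Ju} in the spectral aspect, and to Peng \cite{Peng} in the weight aspect. For an arbitrary fixed level see \cite{BMN} and \cite{BJN}.

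When the level varies, the Weyl exponent is known for levels of special shape. The cubic moment gives it for square conductors under local conditions \cite{CI}, \cite{PY}, \cite{HPY}. Cubic levels are treated in \cite{MZ} and \cite{Y2}. Khan \cite{Kh} obtained it for the twist of a form of prime level by a character of comparable conductor.

For general levels subconvexity is due to Michel and Venkatesh \cite{MV}. The best uniform estimate known to us is
\begin{equation}\label{Yang}
L_f(1/2+it)\ll\left(q(1+|\nu_f|)^2\right)^{\frac14-\frac{1-2\theta}{24}+\epsilon}(1+|t|)^{\frac12-\frac{1-2\theta}{24}+\epsilon}.
\end{equation}
It was proved by Yang \cite{Y1}, who extended a level aspect result of Blomer and Khan \cite{BK}. The first exponent in \eqref{Yang} equals $0.217\ldots$ for $\theta=7/64$. We are not aware of an earlier bound of Weyl strength in which a prime level grows like a power of the weight or of the spectral parameter.

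Both theorems follow from an estimate for the short fourth moment
\[
\M_q(\Omega,X,t):=\sum_{\substack{f\in\New(q)\\|\nu_f^2-\Omega|\le X}}|L_f(1/2+it)|^4.
\]
From now on $T$ is a free parameter.

\begin{thm}\label{thm:moment}
Let $T\ge2$, $q\le T^B$ and $T\le X\le T^{4/3}$. Let $\Omega$ and $t$ be real with $|\Omega|\le T^2$ and $|t|\le T$. Put
\begin{equation}\label{R def}
R:=T^2/X,\qquad \Lambda:=\min\left(q^{\theta},\,1+q^{1/2}R^{\theta-1/2}\right).
\end{equation}
Then
\begin{equation}\label{moment}
\M_q(\Omega,X,t)\ll_{\epsilon,B}T^{\epsilon}\left(qX+(qX)^{1/2}R\Lambda\right).
\end{equation}
If $t=0$ and $q=q_1q_2$ with $q_1,q_2\le R^{1-2\theta}$, then $\Lambda$ may be replaced by $1$.
\end{thm}

To prove \eqref{moment} we convert the moment into triple divisor sums and apply Motohashi's formula \cite{Mo} for the additive divisor problem. For level one this scheme is due to Kuznetsov, see the account by Balkanova and Frolenkov \cite{BF}, and to Jutila and Motohashi \cite{Ju}, \cite{JM}. Roughly speaking, it bounds the off-diagonal part of the moment by
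\begin{equation}\label{dual}
\frac{(qX)^{1/2}}{R}\sum_{t_j\le R}|\lambda_j(q)|\,|L_j(1/2)|^3\,|L_j(1/2+2it)|,
\end{equation}
where the sum is over Maass forms of level one. Dual moments of this shape occur for long spectral averages in \cite{BK}, \cite{BK2} and \cite{Y1}. Since \eqref{dual} carries the factor $q^{1/2}$ rather than $q$, the window $X$ can be shortened as $q$ grows. This is the source of the exponent $1/6$ in the level.

The pointwise bound for $\lambda_j(q)$ gives Theorem \ref{thm:all levels}, but it misses \eqref{Weyl} whenever $q$ is a power of $T$. We avoid this loss by proving that
\begin{equation}\label{twisted intro}
\sum_{t_j\le K}L_j(1/2)^4\lambda_j(D)^2\ll(DK)^{\epsilon}\left(K^2+DK^{1+2\theta}\right).
\end{equation}
Here $\theta$ affects only the admissible size of $D$.

Two further features make the argument uniform in $t$ and $\nu_f$. First, holomorphic and Maass forms are weighted by one entire function of $\nu_f^2$. Its Bessel transform is then localized by a recurrence relation (Lemma \ref{lem:phi}). Second, all phases are kept exact, so that the stationary point is given by a linear equation (Lemma \ref{lem:single}). The result of \cite{JM} is not assumed. It is recovered by applying our inequality to its own right-hand side.

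\section{Notation and preliminaries}

We assume that $T$ is large, fix a small $\delta>0$ and put $E:=T^{\delta}$. All levels, twists and lengths below are bounded by a fixed power of $T$. We write $A\lc B$ if $A\ll E^CB$ with an absolute constant $C$. A quantity is negligible if it is $O_A(T^{-A})$ for every $A$. A smooth function $b$ is called $F$-flat if
\[
(x_1\partial_{x_1})^{j_1}\cdots(x_n\partial_{x_n})^{j_n}b\ll_{j_1,\dots,j_n}F^{j_1+\dots+j_n}
\]
for all $j_1,\dots,j_n\ge0$. When a fixed weight is removed by Mellin inversion, the integral is cut at height $E$ with a negligible error.

Let $d(n)$ be the divisor function and $S(m,n;c)$ the Kloosterman sum. Thus
\begin{equation}\label{Ramanujan}
S(h,0;c)=\sum_{a\mid(c,h)}a\mu(c/a).
\end{equation}
By $\zeta_q(s)$ we denote the zeta function without its Euler factors at $p\mid q$. For Maass forms of level one we write $t_j$, $\lambda_j(n)$ and $L_j(s)$.

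For repeated integration by parts we use \cite[Lemma 8.1]{BKY}.

\begin{lem}\label{lem:ibp}
Let $b$ be supported on an interval $J$ and satisfy $b^{(j)}\ll_jU^{-j}$. Let $\psi$ be real, with $|\psi'|\ge\kappa$ and $\psi^{(j)}\ll_jPQ^{-j}$ on $J$ for $j\ge2$, where $P\ge1$. Then
\[
\int b(x)e^{i\psi(x)}dx\ll_A|J|\left((\kappa Q/\sqrt{P})^{-A}+(\kappa U)^{-A}\right).
\]
\end{lem}

\begin{lem}\label{lem:afe}
There is a smooth function $w$ supported on $[1,2]$ with the following property. Put
\[
P_f(N,t):=\sum_n\frac{d(n)\lambda_f(n)}{n^{1/2+it}}w\left(\frac nN\right).
\]
If $f\in\New(q)$ and $q(1+|\nu_f+2it|)(1+|\nu_f-2it|)\le C\le T^{O(1)}$, then
\[
|L_f(1/2+it)|^4\lc\sum_{N\le EC}\int_{-E}^{E}|P_f(N,t+v)|^2dv+T^{-A},
\]
where $N$ runs over the powers of $\sqrt2$ exceeding $1/2$.
\end{lem}
\begin{proof}
Apply \cite[Theorem 5.3]{IK} to
\[
L_f(s)^2=\zeta_q(2s)\sum_n d(n)\lambda_f(n)n^{-s}.
\]
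This bounds $|L_f(1/2+it)|^2$ by the modulus of
\[
\int_{(2)}\zeta_q(1+2it+2s)\sum_n\frac{d(n)\lambda_f(n)}{n^{1/2+it+s}}G_f(s)\frac{ds}{s},
\]
where $G_f(s)\ll C^{\Re s}e^{-|\Im s|}$ for fixed $\Re s>0$. Insert a dyadic partition of unity in $n$. For $N>EC$ move the contour far to the right. For $N\le EC$ move it to $\Re s=\delta$ and apply the Cauchy--Schwarz inequality.
\end{proof}

Let $m$ be the measure on $i\mathbb{R}_{\ge0}\cup\{1,3,5,\dots\}$ which equals $2\pi^{-2}r\tanh(\pi r)dr$ at $\nu=2ir$ and has mass $\nu/\pi^2$ at each odd $\nu$. For an even entire function $g$ of rapid decay on both axes put
\[
B_{\nu}(x):=\pi\frac{J_{-\nu}(x)-J_{\nu}(x)}{\sin(\pi\nu/2)},\qquad
\phi_g(x):=\int g(\nu)B_{\nu}(x)dm(\nu).
\]
Take the Kuznetsov formula for $\Gamma_0(q)$ with test function $g(2ir)$. Add to it the Petersson formulas of all even weights $k$, multiplied by $(k-1)g(k-1)/\pi^2$; see \cite[Theorem 16.3, Proposition 14.5]{IK}. Denoting the total spectral side by $\Tr_q(n_1,n_2)$, one has
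\begin{equation}\label{trace}
\Tr_q(n_1,n_2)=\delta_{n_1,n_2}\int g\,dm+\sum_{q\mid c}\frac{S(n_1,n_2;c)}{c}\phi_g\left(\frac{4\pi\sqrt{n_1n_2}}{c}\right).
\end{equation}
We always take
\begin{equation}\label{g def}
g(\nu)=\exp\left(-\frac{(\nu^2-\Omega)^2}{W^2}\right),\qquad W\ge1,\quad|\Omega|\le W^2.
\end{equation}
This function is positive on the whole spectrum, including the exceptional part. Hence every term of $\Tr_q$ defines a nonnegative Hermitian form. A newform $f\in\New(q)$ contributes $\omega_fg(\nu_f)\lambda_f(n_1)\lambda_f(n_2)$, where by \cite{Iw} and \cite{HL}
\begin{equation}\label{weights}
(q(1+|\nu_f|))^{-\epsilon}\ll q\omega_f\ll(q(1+|\nu_f|))^{\epsilon}.
\end{equation}
For $q=1$ every term, including the continuous ones, is a nonnegative multiple of $\lambda(n_1)\lambda(n_2)$ for a real system $\lambda$ of Hecke eigenvalues.

We also need the Voronoi formula \cite[Section 4.5]{IK}. For $(a,c)=1$ and $V\in C_c^{\infty}(0,\infty)$,
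\begin{multline}\label{Voronoi}
\sum_nd(n)e\left(\frac{an}{c}\right)V(n)=\frac1c\int V(y)\left(\log\frac{y}{c^2}+2\gamma\right)dy\\
+\frac1c\sum_{\pm}\sum_nd(n)e\left(\mp\frac{\bar an}{c}\right)\int V(y)\mathcal{J}_{\pm}\left(\frac{4\pi\sqrt{ny}}{c}\right)dy,
\end{multline}
where $e(x)=e^{2\pi ix}$, $\mathcal{J}_+=B_0=-2\pi Y_0$ and $\mathcal{J}_-=4K_0$.

Finally, we record the case $r=1$ of \cite[Theorem 9]{DI}.

\begin{lem}\label{lem:DI}
Let $G(h,n,c)$ be $E^{O(1)}$-flat and supported on $h\asymp H$, $n\asymp N$, $c\asymp C$. Suppose that $\xi:=\sqrt{HN}/C\ll1$. Then for any $s\ge1$ and any sequences $a_h$, $b_n$,
\[
\sum_{s\mid c}\sum_{h,n}a_hb_nS(h,\pm n;c)G(h,n,c)\lc
\frac{C}{\xi^{2\theta}}\Big(1+\sqrt{\tfrac Hs}\Big)\Big(1+\sqrt{\tfrac Ns}\Big)\|a\|_2\|b\|_2.
\]
\end{lem}

\section{Special functions and oscillatory integrals}

For $\nu$ in the support of $m$ we have
\[
B_{2ir}(x)=2\Re\int_{-\infty}^{\infty}e^{i(x\cosh u+2ru)}du,\qquad
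B_{k-1}(x)=i^k\int_{-\pi}^{\pi}e^{i(x\sin u-(k-1)u)}du.
\]
The second derivative test gives, uniformly in $\nu$,
\begin{equation}\label{B bound}
B_{\nu}(x)\ll1+|\log x|.
\end{equation}
For $x\ge2|\nu|+1$ we apply the stationary phase method \cite[Theorem 7.7.6]{Ho} with $|\nu|/x$ as a parameter. It gives Debye's expansion
\begin{equation}\label{Debye}
B_{\nu}(x)=x^{-1/2}\Re\left(a_{\nu}(x)e^{i\omega(x)}\right)+O_A(x^{-A}),\qquad x\omega'(x)=\sqrt{x^2-\nu^2},
\end{equation}
where $a_{\nu}$ is $1$-flat uniformly in $\nu$. For $\nu=0$ formula \eqref{Debye} holds for all $x>0$ with $\omega(x)=x$ and no error term, because $B_0=\Re(2\pi iH_0^{(1)})$.

\begin{lem}\label{lem:phi}
For $g$ as in \eqref{g def} and every integer $n\ge0$ one has
\[
\phi_g(x)\ll_nW(x/W)^{2n}(1+|\log x|).
\]
\end{lem}
\begin{proof}
Let $\mathcal{C}$ be the union of the broken lines $-i\infty\to-i\to+\infty-i$ and $+\infty+i\to i\to i\infty$. Then
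\begin{equation}\label{contour}
\phi_g(x)=\frac{1}{2\pi i}\int_{\mathcal{C}}\frac{\nu g(\nu)J_{\nu}(x)}{\cos(\pi\nu/2)}d\nu.
\end{equation}
Indeed, the right-hand side is the integral over the imaginary axis plus the residues at $1,3,5,\dots$. These give the continuous and the discrete part of $\phi_g$, respectively.

All poles are real, so $\mathcal{C}$ may be translated by $\pm1$. Introduce Wilson's divided difference operator
\[
\Wd g(\nu):=\frac{g(\nu+1)-g(\nu-1)}{2\nu},
\]
which preserves even entire functions. The recurrence $2\nu J_{\nu}=x(J_{\nu-1}+J_{\nu+1})$ turns \eqref{contour} into
\[
\phi_g(x)=\frac{x}{2\pi i}\int_{\mathcal{C}}\frac{\nu\,\Wd g(\nu)J_{\nu}(x)}{\cos(\pi(\nu+1)/2)}d\nu.
\]
A second application gives $\phi_g=-x^2\phi_{\Wd^2g}$. Hence $\phi_g=(-x^2)^n\phi_{\Wd^{2n}g}$.

Write $g(\nu)=G(\nu^2)$. By induction, $\Wd^ng(\nu)$ is $2^nn!$ times the divided difference of $G$ at the points $(\nu-n+2j)^2$, $0\le j\le n$. By the Hermite--Genocchi formula, $|\Wd^ng(\nu)|\le2^n\sup|G^{(n)}|$, where the supremum is over the convex hull of these points.

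Let $y=(\nu^2-\Omega)/W$ be real. Then $|\nu|\le W(1+|y|^{1/2})$. So every $z$ in the hull satisfies $(z-\Omega)/W=y+O_n(1+|y|^{1/2})$, and therefore
\[
\Wd^ng(\nu)\ll_nW^{-n}e^{-y^2/2}.
\]
Since $\int e^{-y^2/2}dm\ll W$, the lemma follows from \eqref{B bound}.
\end{proof}

In the rest of this section $\nu^2$ and $t$ are real, $\omega$ is as in \eqref{Debye}, and
\begin{equation}\label{R0 def}
|\nu|,|t|\ll\frac YE,\qquad\Delta:=-\frac{\nu^2+4t^2}{2},\qquad R_0:=\frac{|\Delta|}{Y}.
\end{equation}
For real $\rho\ll YE^{-1/2}$ let $\Psi_{\rho}$ be any function on $[Y,2Y]$ such that
\begin{equation}\label{Psi rho}
x\Psi_{\rho}'(x)=\sqrt{x^2-\nu^2}-\sqrt{x^2+2\rho x+4t^2}.
\end{equation}

\begin{lem}\label{lem:single}
Let $R_0\ge E^{10}$, and let $b$ be $E^4$-flat and supported on $[Y,2Y]$. Then
\[
\int b(x)e^{i\Psi_{\rho}(x)}\frac{dx}{x}\lc R_0^{-1/2}.
\]
The integral is negligible unless $|\rho|\asymp R_0$.
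\end{lem}
\begin{proof}
Let $2x\sigma(x)$ be the sum of the two square roots in \eqref{Psi rho}. Then $E^{1/2}(\sigma-1)$ is $1$-flat and
\[
x\Psi_{\rho}'(x)=\frac{\Delta/x-\rho}{\sigma(x)}.
\]
We use $\log x$ as the variable. If $|\rho|\notin[R_0/4,4R_0]$, the first derivative of the phase is $\gg R_0+|\rho|$ and all higher ones are $\ll R_0+|\rho|$. Thus Lemma \ref{lem:ibp} applies. Otherwise the second derivative is $-\Delta/(x\sigma)+O(R_0E^{-1/2})$, and we use the second derivative test.
\end{proof}

\begin{lem}\label{lem:double}
Let $R_0\ge E^{10}$ and $0<Z\ll E^{-1/2}$. Let $b(x,z)$ be $E$-flat and supported on $x\in[Y,2Y]$, $|z|\in[Z,2Z]$. For real $\rho$ put
\[
I(\rho):=\iint b(x,z)e^{i\Psi(x,z)}\frac{dx\,dz}{x|z|},
\]
where
\[
\Psi(x,z):=\omega(x)-x(1+z)-2t\log x+(\rho-2t)\log|z|-(\rho+2t)\log(2+z).
\]
Then $I(\rho)\ll_A(T+|\rho|)^{-A}$ unless
\begin{equation}\label{support}
|\rho|\asymp R_0,\qquad YZ\ll|t|+R_0,
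\end{equation}
in which case $I(\rho)\lc(YZR_0)^{-1/2}$.
\end{lem}
\begin{proof}
One has
\[
z\partial_z\Psi=\rho-2t-xz-(\rho+2t)\frac{z}{2+z}.
\]
If $|\rho|$ exceeds a large multiple of $YE^{-1/2}$, this has size $|\rho|\gg R_0$, and it suffices to integrate by parts in $z$. So assume that $\rho\ll YE^{-1/2}$. Put
\[
v_0=\rho-2t,\qquad 2x\sigma_1=\sqrt{x^2+2\rho x+4t^2}+x+2t,\qquad\kappa=\frac{1}{2x\sigma_1+v_0}.
\]
The functions $E^{1/2}(\sigma_1-1)$ and $Y\kappa$ are $1$-flat. A direct calculation gives
\[
1/\sigma_1=1-(\rho+2t)\kappa.
\]
Substitute $z=v/(x\sigma_1)$, so that $|v|\asymp V:=YZ$. By the last identity,
\begin{equation}\label{phase split}
\Psi=\Psi_{\rho}(x)+v_0\log|v|-(v-v_0)+\Xi(x,v),
\end{equation}
where $\Psi_{\rho}$ depends only on $x$ and
\[
\Xi(x,v)=(\rho+2t)\big(\kappa(v-v_0)-\log(1+\kappa(v-v_0))\big).
\]
Consequently,
\begin{equation}\label{v derivative}
\partial_v\Psi=\frac{v_0-v}{v}\left(1+O(E^{-1})\right).
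\end{equation}

For $v_0\ne0$ the point $z_0=v_0/(x\sigma_1)$ is thus stationary. Hence
\[
x\Psi_{\rho}'(x)=x\omega'(x)-x(1+z_0)-2t.
\]
Since $x(1+z_0)+2t=\sqrt{x^2+2\rho x+4t^2}$, the function $\Psi_{\rho}$ satisfies \eqref{Psi rho}. For $v_0=0$ this holds by continuity.

Let $D=E^2(1+V)^{1/2}$. For $j\ge2$ we have $\partial_v^j\Psi\ll(1+V+|v_0|)V^{-j}$. On $|v-v_0|\ge D$ formula \eqref{v derivative} gives $|\partial_v\Psi|\gg D/V$, and even $|\partial_v\Psi|\gg(D+|v_0|)/V$ if $|v_0|\ge10V$. By Lemma \ref{lem:ibp} we may therefore restrict the integral smoothly to $|v-v_0|\le2D$.

The remaining set of $v$ is empty unless $V\ll|v_0|+E^4$. Its measure with respect to $dv/|v|$ is $\ll\min(1,D/V)\lc V^{-1/2}$. On this set $e^{i\Xi}$ is $E^4$-flat in $x$. By \eqref{phase split}, it remains to apply Lemma \ref{lem:single} for each fixed $v$.
\end{proof}

\section{Two additive divisor problems}

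Let $Q_{s-1}$ be the Legendre function of the second kind, so that
\[
2Q_{s-1}(1+2y)=\frac{\Gamma(s)^2}{\Gamma(2s)}y^{-s}{}_2F_1(s,s;2s;-1/y).
\]
For $G\in C_c^{\infty}(0,\infty)$ define
\[
\widehat{G}(s):=\int G(y)Q_{s-1}(1+2y)dy,\qquad
\Theta(\rho):=\frac12\sum_{\pm}\left(1\pm\frac{i}{\sinh\pi\rho}\right)\widehat{G}(\tfrac12\pm i\rho).
\]
Put $\tau_{i\rho}(h):=\sum_{ab=h}(a/b)^{i\rho}$. The next result is \cite[Theorem 3]{Mo}; see also \cite[Theorem 5.1]{BF}.

\begin{thm}\label{thm:Motohashi}
For $h\ge1$ one has
\begin{multline}\label{Motohashi}
\sum_nd(n)d(n+h)G\left(\frac nh\right)=\int G(y)\mathcal{P}_h(\log y,\log(1+y))dy\\
+h^{1/2}\sum_fc_fL_f(1/2)^2\lambda_f(h)\widehat{G}(k_f/2)
+h^{1/2}\sum_j\omega_jL_j(1/2)^2\lambda_j(h)\Theta(t_j)\\
+\frac{h^{1/2}}{\pi}\int_{-\infty}^{\infty}\frac{|\zeta(1/2+i\rho)|^4}{|\zeta(1+2i\rho)|^2}\tau_{i\rho}(h)\Theta(\rho)d\rho.
\end{multline}
Here $\mathcal{P}_h$ is a quadratic polynomial with coefficients $O(h^{1+\epsilon})$. The first sum is over holomorphic eigenforms $f$ of level one and weight $k_f$, and $c_f\ll k_f^{O(1)}$.
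\end{thm}

We use it together with the classical formula
\begin{equation}\label{Legendre}
Q_{s-1}(\cosh a)=\frac{\sqrt{\pi}\,\Gamma(s)}{\Gamma(s+1/2)}e^{-sa}{}_2F_1\left(\tfrac12,s;s+\tfrac12;e^{-2a}\right).
\end{equation}
For $\Re s>0$ all Taylor coefficients of the last factor have modulus at most $1$. For $e^{-2a}\le1/2$ this factor is therefore a $1$-flat function of $e^{-a}$, uniformly in $s$.

The second problem contains a large coefficient $\ell$ and an average over the shift.

\begin{lem}\label{lem:averaged}
Let $\ell\ge1$ be an integer, $N\gg1$, $0<H\ll\min(\ell,E^{-6}\ell N)$ and $\beta\asymp E^3/H$. Put
\[
b_h=e(-\beta h)\sum_{c\le\sqrt{\ell}}\gamma_c\frac{S(h,0;c)}{c},\qquad|\gamma_c|\le1.
\]
Let $F(y,h)$ be smooth and supported on $y\asymp N$, $|h|\le H$, with $\partial_y^i\partial_h^jF\ll(E^2/N)^iH^{-j}$. Then
\[
\sum_{h\in\mathbb{Z}}b_h\sum_nd(n)d(\ell n+h)F(n,h)\lc N\sqrt{\ell}+\ell N\left(\frac{H}{\ell N}\right)^{1/2-\theta}.
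\]
\end{lem}
\begin{proof}
The term $h=0$ is $\lc N\sqrt{\ell}$. For $h\ne0$ we have $b_h\lc1$ by \eqref{Ramanujan}.

Let $\eta$ be smooth, with $\eta(y)+\eta(1/y)=1$ and $\eta(y)=0$ for $y\ge2$. Symmetric partitions of this kind are used in \cite{Me} and \cite{BF}. Then
\[
d(n)=2\sum_{a\mid n}\eta(a^2/n).
\]
The integer $\ell n+h$ now runs over the class $h$ modulo $\ell a$. We detect this class by additive characters and apply \eqref{Voronoi}. The sum over $n$ becomes
\begin{equation}\label{after Voronoi}
\sum_{a\ll\sqrt N}\frac1a\sum_{r\mid\ell a}\frac1r\Big(S(h,0;r)F_0(h)+\sum_{\pm}\sum_md(m)S(h,\pm m;r)F_{\pm}(h,m)\Big),
\end{equation}
where
\begin{align*}
F_0(h)&=2\int F(y,h)\eta(a^2/y)\left(\log\frac{\ell y+h}{r^2}+2\gamma\right)dy,\\
F_{\pm}(h,m)&=2\int F(y,h)\eta(a^2/y)\mathcal{J}_{\pm}\left(\frac{4\pi\sqrt{m(\ell y+h)}}{r}\right)dy.
\end{align*}

We claim that
\begin{equation}\label{zero frequency}
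\sum_{h\ne0}S(h,0;c)S(h,0;r)e(-\beta h)F_0(h)\lc Ncr.
\end{equation}
If $\beta\ge1/4$, then $H\lc1$ and this is trivial. Otherwise add the term $h=0$, open both Ramanujan sums and apply Poisson summation. Since $\beta H\asymp E^3$, a pair of fractions $a_1/c$, $a_2/r$ is negligible unless
\[
0<\|a_1/c+a_2/r\|\le2\beta.
\]
There are at most $4\beta[c,r](c,r)=4\beta cr$ such pairs, and each contributes $\lc NH$. This proves \eqref{zero frequency}. Hence the terms with $F_0$ contribute $\lc N\sqrt{\ell}$ in total.

In the remaining terms put $k=(r,\ell)$ and $a=a'r/k$, so that $r\ll k\sqrt N$. The condition $(r,\ell)=k$ is detected by $\sum\mu(s/k)$, summed over $s$ with $k\mid s\mid(r,\ell)$. Split into smooth dyadic ranges $|h|\asymp H_1$, $m\asymp M_1$, $r\asymp C$. By integration by parts and the decay of $K_0$, the integral $F_{\pm}$ is negligible unless $M_1\ll E^6C^2/(\ell N)$. In that case
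\[
M_1\lc k^2/\ell\le s,\qquad\xi=\frac{\sqrt{H_1M_1}}{C}\ll E^3\left(\frac{H}{\ell N}\right)^{1/2}\ll1.
\]
Moreover, $F_{\pm}/(N\log T)$ is $E^3$-flat in $h,m,r$. For fixed $k,s,a'$, Lemma \ref{lem:DI} now gives the bound
\[
\lc\frac{kN}{a'C^2}\cdot\frac{C}{\xi^{2\theta}}\left(\frac{\ell}{k}\right)^{1/2}\sqrt{H_1M_1}\le\frac{\ell N}{a'}\xi^{1-2\theta}.
\]
Summation over $k,s,a'$ completes the proof.
\end{proof}

\section{From the trace formula to triple divisor sums}

Let $w$ be as in Lemma \ref{lem:afe}. We study the sums
\begin{equation}\label{K def}
\Kl:=\sum_{q\mid c}\sum_{m,n}\frac{d(m)d(n)}{m^{1/2+it}n^{1/2-it}}w\Big(\frac mM\Big)w\Big(\frac nN\Big)\frac{S(m,\ell n;c)}{c}U\Big(\frac{4\pi\sqrt{\ell mn}}{c}\Big).
\end{equation}
Here $U(x)=x^{-1/2}a(x)e^{i\omega(x)}$, the phase $\omega$ is as in \eqref{Debye}, and $a$ is $1$-flat and supported on $[Y,2Y]$.

\begin{lem}\label{lem:reduction}
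Let $g$ be given by \eqref{g def} with $W\ge E^5$, and let $|\Omega|^{1/2},|t|\ll W/E^2$. Then
\[
\sum_{m,n}\frac{d(m)d(n)}{m^{1/2+it}n^{1/2-it}}w\Big(\frac mM\Big)w\Big(\frac nN\Big)\Tr_q(m,\ell n)\lc W(1+\sup|\Kl|).
\]
The supremum is over the sums \eqref{K def}, possibly with $-t$ in place of $t$, for which
\begin{equation}\label{ranges}
|\nu^2-\Omega|\le EW,\qquad Y\gg W/E.
\end{equation}
In particular, $|\nu|,|t|\ll Y/E$.
\end{lem}
\begin{proof}
The diagonal in \eqref{trace} contributes $\lc W$. By Lemma \ref{lem:phi}, the arguments $x\ll W/E$ of $\phi_g$ are negligible. Split the other arguments dyadically. The part of $\phi_g$ with $|\nu^2-\Omega|>EW$ is negligible by \eqref{B bound}. In the remaining part insert \eqref{Debye}. Complex conjugation reduces the phase $-\omega$ to $\omega$ and changes the sign of $t$.
\end{proof}

\begin{lem}\label{lem:triple}
Under these conditions one has, up to a negligible error,
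\begin{multline}\label{triple}
\Kl=\frac{1}{\sqrt{\ell}}\sum_{q\mid c}\sum_{m,n}\frac{d(m)d(n)S(m-\ell n,0;c)}{c^{1+2it}n^{1-2it}}w\Big(\frac nN\Big)\\
\times\int w\Big(\frac{x^2c^2}{16\pi^2\ell nM}\Big)b(x,z)e^{i(\omega(x)-x(1+z)-2t\log x)}\frac{dx}{x},
\end{multline}
where $z=\sqrt{m/(\ell n)}-1$. The function $b$ is supported on $x\in[Y,2Y]$, $|z|\le E^{-1/2}$, and satisfies $(x\partial_x)^i\partial_z^jb\ll E^{j/2}$.
\end{lem}
\begin{proof}
Open the Kloosterman sum and apply \eqref{Voronoi} to the sum over $m$. Substitute $x=4\pi\sqrt{\ell ny}/c$. Then
\[
y^{-1/2}dy=\frac{c\,dx}{2\pi\sqrt{\ell n}},\qquad\Big(\frac ny\Big)^{it}=\Big(\frac{4\pi\sqrt{\ell}\,n}{xc}\Big)^{2it},
\]
and the argument of $\mathcal{J}_{\pm}$ is $x(1+z)$.

The derivative of $\omega(x)-2t\log x$ is $1+O(1/E)$. By Lemma \ref{lem:ibp}, the main term of \eqref{Voronoi} and the terms with $K_0$ are negligible. For $\mathcal{J}_+$ use \eqref{Debye} with $\nu=0$. The resulting phases have derivatives $1\pm(1+z)+O(1/E)$. Thus only the lower sign and the range $|z|\le E^{-1/2}/2$ matter. Inserting a smooth cutoff in $z$ gives \eqref{triple}.
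\end{proof}

\section{Analysis of the twisted moment of level one}

The following result contains \eqref{twisted intro}.

\begin{thm}\label{thm:twisted}
For $1\le K,D\le T^{O(1)}$ and real $u\ll E$ one has
\[
\sum_{t_j\le K}|L_j(1/2+iu)|^4\lambda_j(D)^2\lc K^2+DK^{1+2\theta}.
\]
\end{thm}
\begin{proof}
By Lemma \ref{lem:afe}, we may replace the fourth power by $|P_j(M,t)|^2$ with $M\ll E^3K^2$ and $t\ll E$. By \eqref{weights} and positivity, we may then extend the sum to the whole spectrum of level one with the weight \eqref{g def}, where $\Omega=0$ and $W=E^{10}K^2$.

The Hecke relations give
\[
\lambda(D)^2\lambda(n)=\sum_{D_1\mid D}\ \sum_{a\mid(D_1^2,n)}\lambda\Big(\frac{D_1^2n}{a^2}\Big),\qquad
d(an)=\sum_{b\mid(a,n)}\mu(b)d\Big(\frac ab\Big)d\Big(\frac nb\Big).
\]
Hence $\lambda(D)^2\overline{P(M,t)}$ is a linear combination of the sums
\[
\sum_n\frac{d(n)\lambda(\ell n)}{n^{1/2-it}}w\Big(\frac nN\Big),\qquad\ell=\frac{D_1^2b}{a}\le D^2,\quad N=\frac{M}{ab}.
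\]
The number of these sums and their coefficients are $\lc1$. By Lemma \ref{lem:reduction}, it is enough to show that
\begin{equation}\label{twisted goal}
\Kl\lc1+\sqrt{\ell}\,Y^{\theta-1/2}
\end{equation}
for $q=1$, $Y\gg E^9K^2$ and $\nu^2\ll E^2Y$.

In \eqref{triple} we now have $c\asymp\sqrt{\ell MN}/Y$, so that $c\le\sqrt{\ell}$. The factor $e^{i(\omega(x)-x-2t\log x)}$ is $E^2$-flat. Put $h=m-\ell n$ and $H=E^3\ell N/Y$. If $|h|\ge H/2$, then $|z|\gg E^3/Y$ and the integral is negligible. So we may restrict smoothly to $|h|\le H$.

On this range $xz=xh/(2\ell n)+O(E^6/Y)$, and the remainder can be absorbed in the amplitude. Substitute $x=4\pi\ell n\beta$, so that $\beta\asymp E^3/H$ and the oscillating factor becomes $e(-\beta h)$. Move the integral over $\beta$ outside and separate $c$ from $n$ by Mellin inversion.

As a result, $\Kl$ is bounded by $(\sqrt{\ell}N)^{-1}$ times a sum of the type considered in Lemma \ref{lem:averaged}. The hypotheses hold because $H\ll E^{-3}\ell$ and $H/(\ell N)=E^3/Y\ll E^{-6}$. This proves \eqref{twisted goal}.
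\end{proof}

\section{Analysis of $\Kl$ for level $q$}

Let $\alpha$ be the infimum of all $a\ge0$ such that
\begin{equation}\label{alpha def}
\sum_{t_j\le K}|L_j(1/2+iu)|^4\ll K^{2+a}\quad\text{for all }K\ge1,\ |u|\le K^{3/2}.
\end{equation}
It is finite by the convexity bound. We show in Section \ref{sec:proofs} that $\alpha=0$.

In this section $q,T,X,R,\Lambda$ are as in Theorem \ref{thm:moment}, and $\Delta,R_0$ are as in \eqref{R0 def}. We consider \eqref{K def} with $\ell=1$ and $M=N$ under the conditions
\begin{equation}\label{conditions}
|\nu|,|t|\le2T,\qquad Y\gg EX,\qquad N\ll Eq(|\Delta|+E^3X).
\end{equation}
They imply
\begin{equation}\label{consequences}
R_0\ll R,\qquad\frac{N}{qY}\lc1+R_0.
\end{equation}

\begin{lem}\label{lem:K}
Under \eqref{conditions} one has
\[
\Kl\lc1+(qX)^{-1/2}R^{1+\alpha/2}\Lambda.
\]
If $|t|\le E$ and $q=q_1q_2$ with $q_1,q_2\le R^{1-2\theta}$, then $\Lambda$ may be replaced by $1$.
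\end{lem}

The proof occupies the rest of the section. We first dispose of small $R_0$.

\begin{lem}\label{lem:trivial}
One has $\Kl\lc N/(qY)$.
\end{lem}
\begin{proof}
By the second derivative test and integration by parts, the Mellin transform of $U$ satisfies
\[
\widetilde{U}(iy)\ll Y^{-1}(1+|y|/Y)^{-3}.
\]
Separate $m$ and $n$ in \eqref{K def} by Mellin inversion, open the Kloosterman sum and apply the Cauchy--Schwarz inequality. Orthogonality and the mean value theorem for Dirichlet polynomials give
\[
\sum_{a\bmod c}\int_{-Y'}^{Y'}\Big|\sum_{n\le2N}a_nn^{iy}e\Big(\frac{an}{c}\Big)\Big|^2dy\ll(cY'+N)\sum_n|a_n|^2.
\]
Since $c\asymp N/Y$, each modulus contributes $\lc1$. There are $O(N/(qY))$ moduli.
\end{proof}

By \eqref{consequences} we may assume from now on that $R_0\ge E^{10}$.

\begin{lem}\label{lem:diagonal}
The terms with $m=n$ contribute $\lc1$ to \eqref{triple}.
\end{lem}
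\begin{proof}
Restrict the sum to $c\ll N/Y$ and remove the weight $w$ inside the integral by Mellin inversion. For $z=0$ the phase satisfies \eqref{Psi rho} with $\rho=2t$. By Lemma \ref{lem:single}, we may assume that $|t|\asymp R_0$, and the integral is $\lc R_0^{-1/2}$.

The sum over $n$ is $\lc1$. The sum over $c$ has the form
\[
\sum_{q\mid c}\frac{\varphi(c)}{c^{1+iy}}=\sum_a\frac{\mu(a)}{a}\sum_{[a,q]\mid c}c^{-iy},\qquad|y|\asymp R_0.
\]
By \eqref{consequences} each inner sum has $\lc R_0$ terms. Van der Corput's estimate
\[
\sum_{n\le x}n^{-iy}\ll|y|^{1/2}\log|y|+x/|y|
\]
shows that the sum over $c$ is $\lc R_0^{1/2}$.
\end{proof}

Consider the terms with $h:=|m-n|\ge1$. Fix the sign of $z$ and split smoothly into $O(\log T)$ ranges $|z|\in[Z,2Z]$. Since $h=n|z(2+z)|$, we have $h\asymp NZ$ and $c\asymp N/Y$. We record this by redundant factors $V(h/(NZ))V(cY/N)$ with a fixed $V\in C_c^{\infty}(0,\infty)$. Then we remove both weights $w$ by Mellin inversion on the imaginary axis.

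Writing $n$ for the smaller of $m$ and $n$, we are left with
\begin{equation}\label{shifted}
\sum_{q\mid c}\sum_{h\ge1}\frac{S(h,0;c)}{c^{1+2it+iv_1}h^{1-2it+iv_2}}V\Big(\frac{cY}{N}\Big)V\Big(\frac{h}{NZ}\Big)\sum_nd(n)d(n+h)G\Big(\frac nh\Big),
\end{equation}
where $v_1,v_2\ll E$ and
\[
G(y)=Z|z(2+z)|^{-2it}\int b_1(x,z)e^{i(\omega(x)-x(1+z)-2t\log x)}\frac{dx}{x}.
\]
Here $b_1$ is $E$-flat and supported as in Lemma \ref{lem:double}. The variables are related by $(1+z)^2=(1+1/y)^{\pm1}$, where the sign is that of $z$.

Apply Theorem \ref{thm:Motohashi}. If $1+2y=\cosh a$, then for either sign
\[
e^{-a}=\frac{\sqrt{1+y}-\sqrt y}{\sqrt{1+y}+\sqrt y}=\frac{|z|}{2+z},\qquad\Big|\frac{dy}{dz}\Big|\asymp\frac{1}{z^2}.
\]
By \eqref{Legendre} and Stirling's formula,
\[
\widehat{G}(1/2+i\rho)=Z^{1/2}(1+|\rho|)^{-1/2}I(\rho),
\]
where $I(\rho)$ is an integral as in Lemma \ref{lem:double}. Hence $\Theta(\rho)$ matters only in the range \eqref{support}, and there
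\begin{equation}\label{Theta bound}
\Theta(\rho)\lc Y^{-1/2}R_0^{-1}.
\end{equation}
Near $\rho=0$ the factor $1/\sinh\pi\rho$ is compensated by $|\zeta(1+2i\rho)|^{-2}$.

The main term of \eqref{Motohashi} and the transforms $\widehat{G}(k/2)$ with bounded $k$ lead to integrals of the type $I(0)$, which are negligible. For large $k$, formula \eqref{Legendre} gives $\widehat{G}(k/2)\ll(2Z)^{k/2}$, and $Z\ll E^{-1/2}$. So the holomorphic part is negligible as well.

For a system $\lambda$ of Hecke eigenvalues of level one put
\[
\Hs(\lambda):=\sum_{q\mid c}\sum_{h\ge1}\frac{S(h,0;c)\lambda(h)}{c^{1+2it+iv_1}h^{1/2-2it+iv_2}}V\Big(\frac{cY}{N}\Big)V\Big(\frac{h}{NZ}\Big).
\]
By \eqref{Theta bound} and \eqref{weights}, up to a negligible error the sum \eqref{shifted} is
\begin{equation}\label{spectral}
\lc\frac{1}{Y^{1/2}R_0}\bigg(\sum_{t_j\asymp R_0}L_j(1/2)^2|\Hs(\lambda_j)|+\int_{|\rho|\asymp R_0}|\zeta(1/2+i\rho)|^4|\Hs(\tau_{i\rho})|d\rho\bigg).
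\end{equation}
We may also assume that $YZ\ll|t|+R_0$. Let $\lambda^*(q):=\sum_{D\mid q}|\lambda(D)|$.

\begin{lem}\label{lem:H}
For $t_j\asymp R_0$ and $|\rho|\asymp R_0$ one has
\begin{align}
\Hs(\lambda_j)&\lc\frac{\lambda_j^*(q)}{q^{1/2}}\iint_{u,v\ll E}|L_j(\tfrac12-2it+iu)L_j(\tfrac12+iv)|\,du\,dv+T^{-A},\label{H cusp}\\
\Hs(\tau_{i\rho})&\lc q^{-1/2}R.\label{H Eis}
\end{align}
\end{lem}
\begin{proof}
Let $L(s)=\sum\lambda(n)n^{-s}$. For $\Re s=2$ and $\Re s'=3$, formula \eqref{Ramanujan} gives
\begin{equation}\label{Dirichlet}
\sum_{q\mid c}\sum_{h\ge1}\frac{S(h,0;c)\lambda(h)}{c^{1+s'-s}h^s}
=\frac{1}{\zeta_q(1+s'-s)}\sum_{kD=q}\frac{\mu(k)}{k^{1+s'-s}D^{s'}}\sum_{a,b}\frac{\lambda(Dab)}{a^{s'}b^s}.
\end{equation}
By the Hecke relations, the sum over $a,b$ equals
\[
\frac{L(s)L(s')}{\zeta(s+s')}\prod_{p^n\|D}\frac{\lambda(p^n)-\lambda(p^{n-1})(p^{-s}+p^{-s'})+\lambda(p^{n-2})p^{-s-s'}}{1-p^{-s-s'}},
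\]
where $\lambda(p^{-1})=0$. Thus \eqref{Dirichlet} continues to $\Re s'\ge\Re s\ge1/2$, and its only poles there are those of $L(s)L(s')$. For $\Re s=\Re s'=1/2$ and $|s|,|s'|\le T^{O(1)}$ it is
\[
\lc q^{-1/2}\lambda^*(q)|L(s)L(s')|.
\]

Mellin inversion of the two factors $V$ expresses $\Hs(\lambda)$ as a double integral of \eqref{Dirichlet}. It is essentially supported on $\Im s=-2t+O(E)$ and $\Im s'=O(E)$. Moving first $s$ and then $s'$ to the critical line proves \eqref{H cusp}.

For $\lambda=\tau_{i\rho}$ one has $L(s)=\zeta(s+i\rho)\zeta(s-i\rho)$. Suppose first that $|t|$ exceeds a large multiple of $R_0$. Since $R_0\ge E^{10}$, the truncated contours meet no poles. The Weyl bound for $\zeta(s)$ then gives
\[
\Hs(\tau_{i\rho})\lc q^{-1/2}(TR_0)^{1/3}\ll q^{-1/2}R,
\]
because $T\le R^{3/2}$. If instead $t\ll R_0$, then $NZ=(N/Y)(YZ)\lc qR_0^2$. The trivial bound $|S(h,0;c)|\le(h,c)$ now gives
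\[
\Hs(\tau_{i\rho})\lc(NZ)^{1/2}/q\lc q^{-1/2}R.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:K}]
By \eqref{H Eis} and the fourth moment of $\zeta(s)$, the integral contributes $\lc(qX)^{-1/2}R$ to \eqref{spectral}.

For the discrete part we insert \eqref{H cusp}. It remains to show that
\begin{equation}\label{final goal}
\Sigma:=\frac{1}{R_0}\sum_{t_j\ll R_0}\lambda_j^*(q)L_j(\tfrac12)^2|L_j(\tfrac12+iv)L_j(\tfrac12-2it+iu)|\lc R^{1+\alpha/2}\Lambda
\end{equation}
for $u,v\ll E$. Theorem \ref{thm:twisted} and the pointwise bound for $\lambda_j(D)$ give
\[
\sum_{t_j\ll R_0}\lambda_j^*(q)^2L_j(1/2)^4\lc\min\left(q^{2\theta}R_0^2,\ R_0^2+qR_0^{1+2\theta}\right)\ll R_0R\Lambda^2.
\]
Since $v\ll E$ and $t\ll R^{3/2}$, it follows from \eqref{alpha def} that
\[
\sum_{t_j\ll R_0}|L_j(\tfrac12+iv)|^4\lc R_0^{2+\alpha},\qquad
\sum_{t_j\ll R}|L_j(\tfrac12-2it+iu)|^4\lc R^{2+\alpha}.
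\]
Now H\"older's inequality with exponents $2,4,4$ gives \eqref{final goal}.

Finally, suppose that $|t|\le E$ and $q=q_1q_2$ with $q_1,q_2\le R^{1-2\theta}$. The Hecke relations give $\lambda_j^*(q)\lc\lambda_j^*(q_1)\lambda_j^*(q_2)$. All shifts in $\Sigma$ are now $O(E)$, so Theorem \ref{thm:twisted} applies to each $L$-value. By the Cauchy--Schwarz inequality,
\[
\Sigma\lc\left(R_0+q_1R_0^{2\theta}\right)^{1/2}\left(R_0+q_2R_0^{2\theta}\right)^{1/2}\ll R.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
Write $t_0$ for the shift in the moment. Lemma \ref{lem:afe} applies to all forms in $\M_q(\Omega,X,t_0)$ with a common value
\[
C\asymp q(|\Omega+4t_0^2|+X).
\]
It therefore suffices to estimate $\sum_f|P_f(N,t)|^2$ for $N\le EC$ and $|t-t_0|\le E$.

We use \eqref{weights}, positivity and Lemma \ref{lem:reduction} with $W=E^2X$ and $\ell=1$. This bounds the sum by $\lc qX(1+\sup|\Kl|)$. By \eqref{ranges},
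\[
|\nu^2-\Omega|\le E^3X,\qquad t^2-t_0^2\ll ET\le EX.
\]
Hence \eqref{conditions} holds when $\delta$ is small, and Lemma \ref{lem:K} gives
\begin{equation}\label{with alpha}
\M_q(\Omega,X,t_0)\lc qX+(qX)^{1/2}R^{1+\alpha/2}\Lambda.
\end{equation}
The factor $\Lambda$ may be omitted if $t_0=0$ and $q$ factors as in the theorem.

It remains to determine $\alpha$. Take $q=1$, $\Omega=0$, $X=4K^2$ and $T=X^{3/4}$, so that $R=2K$ and $\Lambda=1$. For $|u|\le K^{3/2}$, inequality \eqref{with alpha} becomes
\[
\sum_{t_j\le K}|L_j(1/2+iu)|^4\ll K^{2+\alpha/2+O(\delta)}.
\]
Since $\delta$ is arbitrary, $\alpha\le\alpha/2$. As $\alpha$ is finite, $\alpha=0$, and \eqref{moment} follows.
\end{proof}

In the last two proofs $T$ is given by \eqref{T def}. We take $\Omega=\nu_f^2$ and keep only the term $f$ in the moment.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $q\le T$ and $X=T^{4/3}q^{-1/3}$. Then $T\le X\le T^{4/3}$, $R=(qT^2)^{1/3}$ and $qX=R^2$. By \eqref{moment},
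\[
|L_f(1/2+it)|^4\ll T^{\epsilon}(qT^2)^{2/3}\Lambda.
\]
By \eqref{R def} one has $\Lambda\le2$ if $q\le R^{1-2\theta}$. This condition is equivalent to $q\le T^{(1-2\theta)/(1+\theta)}$. For $\theta=7/64$ the exponent is $50/71$.

Now let $t=0$ and $T^{50/71}<q\le T$, and suppose that no prime factor of $q$ exceeds $T^{50/71}$. Then $q$ has a divisor $q_1\in[T^{21/71},T^{50/71}]$. Indeed, either a prime factor lies in this interval, or a suitable product of smaller ones does. Since $R\ge T^{64/71}$, both $q_1$ and $q/q_1$ are at most $T^{50/71}\le R^{25/32}$. So the last assertion of Theorem \ref{thm:moment} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all levels}]
If $q>T^{1/\epsilon}$, the convexity bound suffices. Otherwise apply \eqref{moment} with $\Lambda\le q^{\theta}$ and
\[
X=\max\left(T,\ T^{4/3}q^{-(1-2\theta)/3}\right).
\]
This gives $|L_f(1/2+it)|^4\ll T^{\epsilon}\left(qT+q^{2(1+\theta)/3}T^{4/3}\right)$, as required.
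\end{proof}

\end{document}
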